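\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jet}{\mathfrak{j}}
\DeclareMathOperator{\Cin}{Cin}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\title{Nikodym sets and sharp maximal estimates for variable coefficient families of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\gamma(z,v,t)$ be an analytic function of $z\in\R^2$, $v\in\R^d$ and $t\in\R$. We study the local maximal operator
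\[
\M_\gamma f(z):=\sup_v\Big|\int f(t,\gamma(z,v,t))\,dt\Big|.
\]
\begin{enumerate}
\item For $d=1$ we characterize the functions $\gamma$ for which $\M_\gamma$ is bounded on some $L^p$ with $p<\infty$, and we determine the critical exponent. Chen and Guo did this for translation-invariant families and asked about the general case.
\item For every $d$ we find the exact range of $p$ in which the $\delta$-thickened operator has norm $O(\delta^{-\epsilon})$. We also characterize the families with high frequency decay, and determine the critical exponent of $\M_\gamma$ for them.
\item For smooth $\gamma$ with non-vanishing $d$-parameter cinematic curvature, $\M_\gamma$ is bounded on $L^p$ if and only if $p>d+1$. This solves a problem of Chang, Chen, Guo, Shen, Yang and Zahl.
\end{enumerate}
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $Z\subset\R^2$ and $V\subset\R^d$ be compact boxes and let $I_0$ be a compact interval, all with non-empty interior. Let $\gamma$ be real analytic in a neighborhood of $Z\times V\times I_0$. Define
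\begin{equation}
\M_\gamma f(z):=\sup_{v\in V}\Big|\int_{I_0}f(t,\gamma(z,v,t))\,dt\Big|,\qquad z=(x,y)\in Z.
\end{equation}
We call $\M_\gamma$ bounded on $L^p$ if $\|\M_\gamma f\|_{L^p(Z)}\lesssim\|f\|_{L^p(\R^2)}$ for $f\in C_c(\R^2)$. The choice $d=1$, $\gamma=y-\gamma_0(v,x-t)$ gives, after localization, the translation-invariant operators of Chen and Guo \cite{CG24}.

Write $u=(z,v)\in U:=Z\times V$ and $\gamma_u:=\gamma(u,\cdot)$. Let $\|\cdot\|_I$ be the sup norm on $I$, and put $\|\cdot\|:=\|\cdot\|_{I_0}$. Let $d_\gamma$ be the largest dimension, for $u\in U$, of the span of the functions $\partial_{v_1}\gamma_u,\dots,\partial_{v_d}\gamma_u$. Our only standing assumption is that $\gamma$ depends on $v$, that is, $d_\gamma\ge1$.

For an interval $I\subset I_0$, a point $u\in U$ and $r>0$, the \underline{shadow}
\begin{equation}
S_I(u,r):=\{z\in Z:\ \|\gamma_{z,v}-\gamma_u\|_I\le r\text{ for some }v\in V\}
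\end{equation}
consists of the points that have a curve staying within $r$ of $\gamma_u$ over $I$.

\subsection{Strongly degenerate condition}

Let $d=1$. The cinematic curvature $\Cin_u(t)$ is the Wronskian, in $t$, of the three functions $\partial_x\gamma_u,\partial_y\gamma_u,\partial_v\gamma_u$. For $\tau>0$ set
\begin{gather}
\Omega(u_0,r,\tau):=\big\{u\in U:\ \|\gamma_u-\gamma_{u_0}\|\le r,\ \ \|\Cin_u\|\le\tau r\|\partial_v\gamma_u\|\big\},\\
\omega(\tau):=\sup_{u_0\in U,\ r>0}\ \frac1{r^2}\int_{\Omega(u_0,r,\tau)}\|\partial_v\gamma_u\|\,du.
\end{gather}

\begin{definition}\label{def:deg}
Let $d=1$. We call $\gamma$ strongly degenerate if
\begin{enumerate}
\item[(1)] $\sup_{u,r}|S_{I_0}(u,r)|/r=\infty$, or
\item[(2)] $\omega(\tau)$ does not tend to $0$ as $\tau\to0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:dich}
Let $d=1$. Then $\M_\gamma$ is bounded on $L^p$ for some $p<\infty$ if and only if $\gamma$ is not strongly degenerate. If $\gamma$ is strongly degenerate, there are $c>0$, open sets $E_n\subset\R^2$ and sets $G_n\subset Z$ such that
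\begin{equation}\label{eq:nik}
\M_\gamma\one_{E_n}\ge c\ \text{ on }G_n,\qquad |E_n|/|G_n|\to0,
\end{equation}
and $E_n$ lies within distance $O(|G_n|)$ of a single curve of the family.
\end{theorem}

Here are two strongly degenerate examples, with $U$ a small box around the origin.
\begin{enumerate}
\item For $\gamma=xy(1+xt+vt^2)$, the shadow $S_{I_0}(0,r)$ contains $\{|xy|\le cr\}$. So condition (1) holds, though only by a logarithm.
\item For $\gamma=y+v(t-x)+v^2(t-x)^2$, taken from \cite{CG24}, we have $\|\partial_v\gamma_u\|\simeq1$ and $\|\Cin_u\|=8|v|^3$. The set $\Omega(0,\tau,\tau)$ contains $\{|y|,|v|\le c\tau\}$, so condition (2) holds.
\end{enumerate}

\subsection{The critical exponent}

For every $d$ define
\begin{equation}\label{eq:pgamma}
p_\gamma:=\inf\Big\{p\ge1:\ \sup_{I,u,r}\frac{|I|^{p-1}|S_I(u,r)|}{r}<\infty\Big\}.
\end{equation}
We will see that $p_\gamma\ge d_\gamma+1$, and that $p_\gamma<\infty$ exactly when $|S_{I_0}(u,r)|\lesssim r$.

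\begin{theorem}\label{thm:sharp}
Let $d=1$, and assume that $\gamma$ is not strongly degenerate. Then $2\le p_\gamma<\infty$, and $\M_\gamma$ is bounded on $L^p$ for $p>p_\gamma$ and unbounded for $p<p_\gamma$.
\end{theorem}

\subsection{Several parameters}

For $0<\delta<1/2$ define the thickened operator
\[
\M^\delta_\gamma f:=\M_\gamma(f^\delta),\qquad f^\delta(t,y):=\frac1{2\delta}\int_{-\delta}^{\delta}|f(t,y+s)|\,ds.
\]

\begin{theorem}\label{thm:eps}
Let $d\ge1$ and $1\le p<\infty$. The estimate $\|\M^\delta_\gamma f\|_p\lesssim_\epsilon\delta^{-\epsilon}\|f\|_p$ holds for every $\epsilon>0$ if and only if
\begin{equation}\label{eq:knappeps}
|S_I(u,r)|\lesssim_\epsilon r^{1-\epsilon}|I|^{1-p}
\end{equation}
for every $\epsilon>0$, uniformly in $I$, $u$ and $0<r<1/2$.
\end{theorem}

Let $P_\delta$ be a Littlewood--Paley projection to frequencies $\simeq\delta^{-1}$ in the second variable.

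\begin{theorem}\label{thm:decay}
Let $d\ge1$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\sup_u|S_{I_0}(u,r)|=o(r)$ as $r\to0$;
\item[(b)] there are $p<\infty$ and $c>0$ with $\|\M_\gamma P_\delta f\|_p\lesssim\delta^c\|f\|_p$ for all $\delta\le1$.
\end{enumerate}
If they hold, then (b) holds for every $p\in(p_\gamma,\infty)$, and $\M_\gamma$ is bounded on $L^p$ for $p>p_\gamma$ and unbounded for $p<p_\gamma$.
\end{theorem}

The next theorem does not need analyticity.

\begin{theorem}\label{thm:cine}
Let $d\ge1$, and let $\gamma$ be smooth near $U\times I_0$. Assume that the Wronskian of $\partial_x\gamma_u,\partial_y\gamma_u,\partial_{v_1}\gamma_u,\dots,\partial_{v_d}\gamma_u$ vanishes nowhere. Then $\M_\gamma$ is bounded on $L^p$ if and only if $p>d+1$.
\end{theorem}

\begin{corollary}\label{cor:poly}
Let $D\ge2$. The operator
\[
\sup_{v_2,\dots,v_D\in\R}\int_0^1|f(x-\theta,\,y-v_2\theta^2-\dots-v_D\theta^D)|\,d\theta
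\]
is bounded on $L^p(\R^2)$ if and only if $p>D$.
\end{corollary}

We now compare these results with earlier work. Bourgain \cite{Bou86} proved the range $p>2$ for circles. Sogge \cite{Sog91} and Mockenhaupt, Seeger and Sogge \cite{MSS92,MSS93} extended it to one-parameter families with non-vanishing cinematic curvature. Iosevich \cite{Ios94} and Li \cite{Li18} treated particular degenerate families. Chen and Guo \cite{CG24} settled all translation-invariant analytic families with $d=1$, using Newton diagrams and resolution of singularities, and asked for variable coefficient versions of their two main theorems. Theorems \ref{thm:dich} and \ref{thm:sharp} are such versions. The definition \eqref{eq:pgamma} is in the spirit of the sublevel condition of Iosevich and Sawyer \cite{IS96}.

For several parameters, Zahl \cite{Zah23} proved sharp bounds for thickened operators under curvature and transversality hypotheses. Together with the local smoothing estimates of Chen, Guo and Yang \cite{CGY23}, they give the range $p>d+1$ in the transversal case. Chang, Chen, Guo, Shen, Yang and Zahl \cite{CCGSYZ} dropped transversality and obtained $p>d+2$ for $d\ge2$. Their Problem 1.1 asks for the sharp range, and Theorem \ref{thm:cine} answers it. Corollary \ref{cor:poly} answers a question in \cite{CGY23}, which asks for boundedness for some finite $p$.

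The paper \cite{CCGSYZ} also determines which analytic families admit Nikodym sets of measure zero. Our shadows are thickened versions of the sets $\beta^*$ used there. Its authors leave open the characterization of bounded $\M_\gamma$, and conjecture that unboundedness always comes from Nikodym sets after a suitable rescaling limit. If such a limit is understood as in their Example 1.1, that is, as a sequence \eqref{eq:nik}, then Theorem \ref{thm:dich} proves the conjecture for $d=1$.

Two questions are not settled here. We do not treat the endpoint $p=p_\gamma$ for $\M_\gamma$ when $p_\gamma>d_\gamma+1$. Also, if $d\ge2$ and $\sup_u|S_{I_0}(u,r)|/r$ is bounded but does not tend to zero, we obtain only Theorem \ref{thm:eps}. This is the one case in which we leave the conjecture of \cite{CCGSYZ} undecided for the operators $\M_\gamma$.

Our proofs work in the space of curves instead of the parameter space. We construct a hypersurface $\Sigma$ in that space, away from which shadows scale as they do for circles. When $d=1$, two curves of $\Sigma$ cannot be tangent on most intervals. If long arcs $v\mapsto\gamma_{z,v}$ run along $\Sigma$, this transversality allows a Nikodym construction. If they do not, it gives $L^2$ orthogonality with no loss, which we combine with local smoothing. For $d\ge2$ we cut the space of curves into random slices parallel to $\Sigma$ and apply Zahl's theorem to a slice.

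\bigskip
\noindent{\bf Notation.}
\begin{enumerate}
\item $A\lesssim B$ means $A\le CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. Constants may depend on $\gamma$, $U$, $I_0$ and Lebesgue exponents. We write $\mathcal H^m$ for Hausdorff measure.
\item Fix real even Schwartz functions $\zeta,\vartheta$ on $\R$. We require that $\widehat\zeta$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$, and that $\widehat\vartheta$ equals $1$ on $\{\frac12\le|\eta|\le2\}$ and is supported in $\{\frac14\le|\eta|\le4\}$. For dyadic $\delta$, let $\Pi_\delta$ and $Q_\delta$ be the multipliers $\widehat\zeta(\delta\eta)$ and $\widehat\vartheta(\delta\eta)$ in the second variable, and let $P_\delta:=\Pi_\delta-\Pi_{2\delta}$. Then $P_\delta=Q_\delta P_\delta$.
\item For $R>0$, $\Pi_R$ means $\Pi_\delta$ with $\delta$ the least dyadic number $\ge R$. The operator $\Pi_0$ is the identity.
\item The letter $\kappa$ denotes the reciprocal of a positive integer, and $\D_\kappa$ is the partition of $[0,1]$ into intervals of length $\kappa$. The concentric triple of an interval $J$ is $3J$.
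\end{enumerate}

\section{Examples}

\subsection{Examples for the sharpness of $p_\gamma$}\label{sec:knapp}

Let $E=\{(t,y):t\in\operatorname{int}I,\ |y-\gamma_u(t)|<2r\}$. Then $|E|=4r|I|$, and
\begin{equation}\label{eq:knapp}
\M_\gamma\one_E\ge|I|\quad\text{and}\quad\M^r_\gamma\one_E\ge|I|\qquad\text{on }S_I(u,r).
\end{equation}
Indicators of open sets are legitimate test functions, by monotone convergence. Hence $\M_\gamma$ is unbounded for $p<p_\gamma$, and \eqref{eq:knappeps} is necessary in Theorem \ref{thm:eps}.

The next example is of the type used in \cite{Zah23}. Put $k=d_\gamma$. After relabeling, there is an interior point $u_0=(z_0,v_0)$ at which $\partial_{v_1}\gamma_{u_0},\dots,\partial_{v_k}\gamma_{u_0}$ are linearly independent on every interval. This is also true in the setting of Theorem \ref{thm:cine}, with $k=d$. The Wronskian of these functions is then non-zero on a dense open set. Fix $t_0$ in that set. By the implicit function theorem, each $z$ near $z_0$ has a parameter $v$ with
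\[
|\gamma_{z,v}(t)-\gamma_{u_0}(t)|\le C|t-t_0|^k.
\]
Thus $|S_I(u_0,C|I|^k)|\gtrsim1$ whenever $t_0\in I$. It follows that $p_\gamma\ge k+1$, and that \eqref{eq:knappeps} forces $p\ge k+1$. Moreover, let $f=(|t-t_0|\log\frac1{|t-t_0|})^{-1}$ on the set
\[
\{(t,y):\ |t-t_0|<\tfrac12,\ \ |y-\gamma_{u_0}(t)|<2C|t-t_0|^k\},
\]
and let $f=0$ elsewhere. Then $f\in L^p$ for $p\le k+1$, while $\M_\gamma f=\infty$ near $z_0$. So $\M_\gamma$ is unbounded for every $p\le d_\gamma+1$.

\subsection{An example of computing $p_\gamma$}\label{sec:poly}

Take $\gamma=y-\sum_{j=2}^Dv_j(x-t)^j$, $Z=[0,1]^2$ and $I_0=[-1,1]$, and let $V$ be a box not containing $0$. Here $d_\gamma=D-1$. Suppose that $\Delta:=\gamma_{z,v}-\gamma_{u}$ satisfies $\|\Delta\|_I\le r$, and fix $t_0\in I$. The coefficient of $(t-t_0)^j$ in $\Delta$ is $O(r|I|^{-j})$. The top coefficient cancels in $\Delta(x)-\frac{x-t_0}D\Delta'(x)$. Since $\gamma_{z,v}(x)=y$ and $\gamma'_{z,v}(x)=0$, we get
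\[
y=\gamma_u(x)-\tfrac{x-t_0}D\gamma_u'(x)+O(r|I|^{1-D}).
\]
Hence $|S_I(u,r)|\lesssim r|I|^{1-D}$, and $p_\gamma=D$. For $I=I_0$ we also have $|\gamma_u'(x)|\lesssim r$, which confines $x$ to a set of measure $O(r^{1/(D-1)})$. So condition (a) of Theorem \ref{thm:decay} holds.

\section{Subanalytic decompositions}

\subsection{Standard facts}

``Definable'' means globally subanalytic, that is, definable in the o-minimal structure $\R_{\rm an}$. Our definable sets depend on parameters, such as the endpoints of $I$, the point $z$, or the center and radius of a ball. All constructions are definable in these parameters, and all constants are independent of them.

We use cell decomposition, definable choice, the monotonicity theorem and dimension theory without comment; see \cite{vdD98}. We also use the following facts.
\begin{enumerate}
\item[(F1)] The members of a definable family have $O(1)$ connected components \cite{vdD98}. In particular, a definable map is $O(1)$-to-one on the set where it is an immersion.
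\item[(F2)] A definable function of $\tau$ that tends to $0$ as $\tau\to0^+$ is $O(\tau^c)$ near $0$, for some $c>0$ \cite{LR97}.
\item[(F3)] For a definable family of functions $g:\R\to\R$, the line splits into $O(1)$ points and open intervals such that $|g(s)|\simeq a|s-b|^\alpha$ on each interval. Here $a\ge0$, $|\alpha|\lesssim1$, and $b$ lies outside the interval. This is the preparation theorem \cite{Par94,LR97}.
\item[(F4)] A definable family of subsets of $\R^n$ splits into finitely many definable families with the following property: two points $a,b$ of a member are joined within that member by a path of length at most $M|a-b|$. The constant $M$ depends only on $n$ \cite{KP06}.
\end{enumerate}
Stratify a set so that the tangent planes of each stratum are nearly constant. Apply (F4) to each stratum and integrate tangent vectors along the paths. This gives:
\begin{enumerate}
\item[(F5)] For $\eta>0$, a definable subset of $\R^n$ of dimension at most $m\le n$ is a union of $O_\eta(1)$ definable pieces, each having all its unit secants within $\eta$ of one $m$-dimensional subspace.
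\end{enumerate}
For $\eta\le1/2$, each piece has a bi-Lipschitz projection into $\R^m$. Hence the part of the set in a ball of radius $r$ has $\mathcal H^m$ measure $O(r^m)$, and is covered by $O((r/\delta)^m)$ balls of radius $\delta\le r$.

Estimates like the next one are known in the theory of Lipschitz stratifications \cite{Par94,NV16,HY16}. We include a proof.

\begin{lemma}\label{lem:grad}
Let $g:\R^m\to\R$ be definable. There is a non-empty closed definable set $Y$ with $\dim Y<m$ such that $|g(a)|\simeq|g(b)|$ whenever $|a-b|\le\frac12\dist(a,Y)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:grad}]
Let $c>0$ be small, and put $q_i=g/\partial_ig$ where $\partial_ig\ne0$. Choose $Y$ so that, on each component of its complement, $g$ is $C^2$ and each of $g$, $\partial_ig$ and $|\partial_iq_i|-c$ has constant sign, possibly zero. It suffices to prove that $|q_i(a)|\ge cR$, where $R=\dist(a,Y)$, since this bounds the gradient of $\log|g|$.

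Suppose this fails, and consider the segment $\{a+se_i:|s|<R\}$. If $|\partial_iq_i|\ge c$ there, then $q_i$ has a zero on the segment, which is impossible. Otherwise $|q_i|\le2cR$ on the segment, so $|\partial_i\log|g||\ge(2cR)^{-1}$. But by (F3) the segment contains an interval of length $\gtrsim R$ on which $\log|g|$ varies by $O(1)$, with constants independent of $c$. For small $c$ this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:power}
Let $X_{s,\tau}$ be a definable family of subsets of a fixed cube in $\R^n$. If $\sup_s|X_{s,\tau}|=o(\tau)$ as $\tau\to0$, then $\sup_s|X_{s,\tau}|\lesssim\tau^{1+c}$ for some $c>0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:power}]
We construct a definable substitute $\mathfrak m$ for Lebesgue measure. For $X\subset\R$, let $\mathfrak m(X)=|X|$. This is definable in families because $X$ is a union of $O(1)$ intervals. For $X\subset\R^n$, let $X^a\subset\R^{n-1}$ be the set of points over which the fiber of $X$ has length at least $a$, and put $\mathfrak m(X)=\sup_{a>0}a\,\mathfrak m(X^a)$. Since $|X|=\int_0^C|X^a|\,da$, induction on $n$ gives
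\[
\mathfrak m(X)\le|X|\lesssim_\epsilon\mathfrak m(X)^{1-\epsilon}.
\]
The function $\tau^{-1}\sup_s\mathfrak m(X_{s,\tau})$ is definable and tends to $0$. Apply (F2), and take $\epsilon$ small.
\end{proof}

\subsection{The space of curves}

Let $I_1$ be a compact interval, with $I_0$ in its interior, such that $\gamma$ is analytic near $U\times I_1$.

\begin{lemma}\label{lem:jets}
There is $N\ge d+1$ such that every difference $\Delta=\gamma_u-\gamma_{u'}$ satisfies
\[
\|\Delta\|_{C^n(I_1)}\lesssim_n\sum_{i\le N}|\Delta^{(i)}(t)|\qquad\text{for all }t\in I_1\text{ and all }n.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:jets}]
Regard $\Delta$ as a function of $(u,u',t)$. The ring of analytic germs at a point is Noetherian. So near each point, some $t$-derivative of $\Delta$ is a combination of the lower ones with analytic coefficients. By differentiation, every higher derivative is a combination of the same lower ones. Compactness gives $N$ with $|\Delta^{(n)}(t)|\lesssim_n\sum_{i\le N}|\Delta^{(i)}(t)|$ for all $n$ and $t$. By Gronwall's inequality, the right side has comparable values at all $t\in I_1$.
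\end{proof}

Let $I=[a,a+|I|]\subset I_0$ be sufficiently short. Put $g_I(t)=g(a+|I|t)$. Let $T_Ig\in\R^{N+1}$ be the Taylor polynomial of $g_I$ of degree $N$ at $0$, with the Euclidean norm on coefficients. By Lemma \ref{lem:jets} and Taylor's theorem,
\begin{equation}\label{eq:taylor}
|I|^N\|\Delta\|_{C^n(I_1)}\lesssim_n|T_I\Delta|,\qquad
\|\Delta_I-T_I\Delta\|_{C^n[-1,2]}\lesssim_n|I|\,|T_I\Delta|.
\end{equation}
In particular $|T_I\Delta|\simeq\|\Delta\|_I$. Passing to limits, we may also take $\Delta$ to be any directional derivative of $\gamma_u$ in $u$. Note that $S_I(u,r)\subset S_{I_0}(u,C|I|^{-N}r)$. Therefore
\begin{equation}\label{eq:finite}
|S_{I_0}(u,r)|\lesssim r\quad\Longrightarrow\quad p_\gamma\le N+1.
\end{equation}

Let $\F_I:=\{(\gamma_u)_I:u\in U\}$. We identify it, through $T_I$, with a compact definable subset of $\R^{N+1}$, and we keep writing $\gamma_u$ for its points. The distance is $|\phi-\psi|$ and the balls are $B(\phi,r)$. For $\mathcal A\subset\F_I$, let $S(\mathcal A)$ be the set of $z$ such that $\gamma_{z,v}\in\mathcal A$ for some $v$.

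Consider a family of functions on an interval that is bounded in every $C^n$ and is identified with a subset of $\R^{N+1}$. We call it \underline{regular} if
\begin{equation}\label{eq:regular}
\|\phi-\psi\|_{C^n}\lesssim_n|\phi-\psi|\lesssim\sum_{i\le N}|(\phi-\psi)^{(i)}(t)|\qquad\text{for all }n\text{ and }t.
\end{equation}
By \eqref{eq:taylor}, $\F_I$ is regular on $[-1,2]$, uniformly in $I$. We say that $\G\subset\F_I$ has \underline{order $m$} on $J\subset[0,1]$ if
\begin{equation}\label{eq:order}
|\phi-\psi|\lesssim\sum_{i<m}|(\phi-\psi)^{(i)}(t)|\qquad\text{for all }\phi,\psi\in\G\text{ and }t\in3J.
\end{equation}

\begin{lemma}\label{lem:good}
There is a constant $C_0$, depending only on $N$, with the following property. For each $\kappa$ there is $\ell_0(\kappa)>0$ such that, if $|I|\le\ell_0(\kappa)$ and $1\le m\le N+1$, then every definable $\G\subset\F_I$ with $\dim\G\le m$ is a union of $O_\kappa(1)$ definable pieces. Each piece has order $m$, with constants depending on $\kappa$, on all but $C_0$ of the intervals $J\in\D_\kappa$.
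\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:good}]
Apply (F5). Each piece comes with an $m$-dimensional space of polynomials of degree at most $N$. The Wronskian of an orthonormal basis of this space is a non-zero polynomial of degree at most $(N+1)^2$. Its norm is $\simeq1$, by compactness. Discard the intervals $J$ for which $3J$ is within $\kappa$ of one of its complex zeros. This removes $O_N(1)$ intervals.

On the triples of the remaining intervals, the Wronskian is $\gtrsim\kappa^{(N+1)^2}$ in absolute value. So the polynomials in the space satisfy the inequality in \eqref{eq:order} with constant $O(\kappa^{-(N+1)^2})$. If $\eta$ and $\ell_0$ are much smaller than $\kappa^{(N+1)^2}$, then by \eqref{eq:taylor} so do the differences $\phi-\psi$.
\end{proof}

For a fixed $t_0$, write $\jet_k\phi:=(\phi(t_0),\dots,\phi^{(k)}(t_0))$.

\begin{lemma}\label{lem:height}
Suppose that $\G\subset\F_I$ has order $k+2$ on $J$ and that $\Sigma'\subset\F_I$ has order $k+1$ on $J$. Let $t_0\in J$. Then there is an $O(1)$-Lipschitz function $H$ on $\F_I$ that vanishes on $\Sigma'$ and satisfies
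\begin{equation}\label{eq:height}
|\phi-\psi|\simeq|\jet_k\phi-\jet_k\psi|+|H(\phi)-H(\psi)|\qquad\text{for }\phi,\psi\in\G.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:height}]
On $\Sigma'$ we have $\phi^{(k+1)}(t_0)=g(\jet_k\phi)$ for a Lipschitz function $g$. Extend $g$ to $\R^{k+1}$ with the same Lipschitz constant, and put $H(\phi)=\phi^{(k+1)}(t_0)-g(\jet_k\phi)$.
\end{proof}

\subsection{The structure of shadows}

For $X\subset Z\times\F_I$ and $\mathcal A\subset\F_I$, let $S_X(\mathcal A)$ be the projection of $X\cap(Z\times\mathcal A)$ to $Z$.

\begin{lemma}\label{lem:skel}
Let $X$ be definable with $\dim X\le m$, where $2\le m\le N+1$. There is a non-empty compact definable set $\Sigma\subset\F_I$ with $\dim\Sigma<m$ such that
\begin{equation}\label{eq:skel}
|S_X(B(\phi,r))|\lesssim(r/\sigma)^2\,|S_X(B(\phi,\sigma))|\qquad\text{whenever }0<r\le\sigma:=\dist(\phi,\Sigma).
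\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:skel}]
The points of $\F_I$ over which $X$ has an infinite fiber form a set of dimension less than $m$. Put its closure into $\Sigma$, together with one arbitrary point. By (F1) and (F5), the rest of $X$ is a union of $O(1)$ graphs of definable maps $\Phi:\G\to Z$, where $\G$ has a bi-Lipschitz projection onto a set $O\subset\R^m$. Regard $\Phi$ as a map on $O$.

Choose a closed definable $Y\subset\R^m$ with $\dim Y<m$ as follows. It contains the boundary of $O$ and the points where $\Phi$ is not $C^1$, and Lemma \ref{lem:grad} holds with this $Y$ for each $2\times2$ minor of $D\Phi$, extended by zero. Add to $\Sigma$ the points of $\overline\G$ that lie over $Y$. Do this for every graph.

To prove \eqref{eq:skel}, we may assume $r\le\sigma/2$ and consider one graph. Let $O_r$ be the projection of $\G\cap B(\phi,r)$, and let $a\in O_r$. A point of $Y$ nearest to $a$ lies in $\overline O$, so it lifts to a point of $\Sigma$. Hence $\dist(a,Y)\gtrsim\sigma$. For small $c$, each coordinate two-dimensional disc of radius $c\sigma$ centered at $a$ therefore lies in $O$ and lifts into $B(\phi,\sigma)$. On this disc the corresponding minor has essentially constant size. The area formula and (F1) give
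\[
\sigma^2\,|{\textstyle\bigwedge^2}D\Phi(a)|\lesssim|S_X(B(\phi,\sigma))|.
\]
By definable choice, $\Phi$ maps some definable $O'\subset O_r$ bijectively onto $\Phi(O_r)$. Then $\dim O'\le2$, so $\mathcal H^2(O')\lesssim r^2$. The area formula on $O'$ gives \eqref{eq:skel}.
\end{proof}

From now on, $\Sigma\subset\F_I$ denotes the set obtained from $X=\{(z,\gamma_{z,v}):(z,v)\in U\}$ and $m=d_\gamma+2$. For this choice $S_X=S$. We write $\sigma(\phi):=\dist(\phi,\Sigma)$.

\section{Strongly degenerate conditions and Nikodym sets}

In this section $d=1$.

\subsection{Strongly degenerate functions}

Let $\Jac_I(u)$ be the three-dimensional Jacobian of $u\mapsto T_I\gamma_u$. Then
\begin{equation}\label{eq:jac}
\Jac_I(u)\lesssim\|\Cin_u\|\lesssim|I|^{-3N}\Jac_I(u).
\end{equation}
Indeed, all terms vanish if $\partial_x\gamma_u,\partial_y\gamma_u,\partial_v\gamma_u$ are dependent. Otherwise, take a basis of their span that $T_I$ maps to an orthonormal set. Then $\Cin_u$ equals $\pm\Jac_I(u)$ times the Wronskian of this basis. By \eqref{eq:taylor}, the sup norm of that Wronskian is $\gtrsim1$ and $\lesssim|I|^{-3N}$.

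Define a measure on $\F_I$ by
\[
\nu(\mathcal A):=\int_{\{u:\ \gamma_u\in\mathcal A\}}|T_I\partial_v\gamma_u|\,du.
\]
This is the integral in $z$ of the length that the path $v\mapsto\gamma_{z,v}$ spends in $\mathcal A$. Each coordinate of the path has $O(1)$ intervals of monotonicity, so
\begin{equation}\label{eq:nu}
\nu(B(\phi,r))\lesssim r\,|S(B(\phi,r))|.
\end{equation}

\begin{lemma}\label{lem:thin}
If $\gamma$ is not strongly degenerate, there is $c>0$ such that
\[
\nu\big(B(\phi,2\delta)\cap\{\sigma\le\delta/K\}\big)\lesssim|I|^{-3N}K^{-c}\delta^2
\]
for all short $I$, all $\phi\in\F_I$, $\delta>0$ and $K\ge1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:thin}]
We first show that $\omega(\tau)\lesssim\tau^c$, working with one fixed short interval $I$. By \eqref{eq:nu}, $\omega$ is bounded. If $\Cin$ vanished identically, $\omega$ would be a positive constant. So $\|\Cin_u\|>0$ for almost every $u$. Let $\Omega'=\Omega(u_0,r,\tau)\setminus\Omega(u_0,r,\tau/2)$. By \eqref{eq:jac}, the area formula and (F1),
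\[
\frac1{r^2}\int_{\Omega'}\|\partial_v\gamma_u\|\,du\simeq\frac1{\tau r^3}\int_{\Omega'}\Jac_I(u)\,du\simeq\frac1\tau\sum_\pi|X_\pi|.
\]
Here $\pi$ runs over the coordinate projections onto $\R^3$, and
\[
X_\pi=\{r^{-1}\pi T_I(\gamma_u-\gamma_{u_0}):u\in\Omega'\}.
\]
These sets are uniformly bounded and have measure $o(\tau)$. By Lemma \ref{lem:power}, they have measure $O(\tau^{1+c})$. Summing over $\tau,\tau/2,\dots$ gives $\omega(\tau)\lesssim\tau^c$.

Now let $I$ be any short interval. Split the integral that defines $\nu$ according to whether $\|\Cin_u\|\le K^{-1/2}\delta\|\partial_v\gamma_u\|$. The part where this holds is $\lesssim\omega(K^{-1/2})r^2$ with $r=C|I|^{-N}\delta$. By \eqref{eq:jac} and the area formula, the other part is
\[
\lesssim K^{1/2}\delta^{-1}|I|^{-3N}\,\mathcal H^3\big(B(\phi,2\delta)\cap\{\sigma\le\delta/K\}\big).
\]
Since $\dim\Sigma\le2$, the last set is covered by $O(K^2)$ balls of radius $\delta/K$. Since $\dim\F_I\le3$, its measure is $O(\delta^3/K)$. The lemma follows.
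\end{proof}

\subsection{Nikodym sets}

\begin{proposition}\label{prop:nik}
If $\gamma$ is strongly degenerate, then sets $E_n,G_n$ as in Theorem \ref{thm:dich} exist.
\end{proposition}

The last step of the proof is a Perron tree construction. For other nonlinear versions of this classical idea, see \cite{CC19} and the references in \cite{CCGSYZ}.

\begin{proof}[Proof of Proposition \ref{prop:nik}]
If condition (1) of Definition \ref{def:deg} holds, use \eqref{eq:knapp} with $I=I_0$. So assume that $|S_{I_0}(u,r)|\lesssim r$ and that $\omega(\tau)\gtrsim1$ for all $\tau$. Fix $\kappa<1/(2C_0)$ and an interval $I$ with $|I|\le\ell_0(\kappa)$. Constants may depend on both.

\medskip\noindent{\it Step 1: small curvature forces a curve to be close to $\Sigma$.}
Let $u$ be an interior point of $U$ with $\sigma(\gamma_u)>0$ and $\partial_v\gamma_u\not\equiv0$. By \eqref{eq:nu} and \eqref{eq:skel}, we have $\nu(B(\gamma_u,\rho))\lesssim\rho^3/\sigma(\gamma_u)$. On the other hand, linearization at $u$ and Fatou's lemma give
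\[
\liminf_{\rho\to0}\rho^{-3}\nu(B(\gamma_u,\rho))\gtrsim\|\partial_v\gamma_u\|/\Jac_I(u)\in(0,\infty].
\]
By \eqref{eq:jac}, we conclude that $\sigma(\gamma_u)\|\partial_v\gamma_u\|\lesssim\|\Cin_u\|$ in the interior of $U$.

\medskip\noindent{\it Step 2: long arcs near $\Sigma$.}
Let $\tau>0$. By Step 1 and $\omega(\tau)\gtrsim1$, there are $\phi_0$ and $r$ such that $\mathcal A=B(\phi_0,Cr)\cap\{\sigma\le C\tau r\}$ satisfies $\nu(\mathcal A)\gtrsim r^2$. Let $\Gamma_z=\mathcal A\cap\{\gamma_{z,v}:v\in V\}$. Then $\int\mathcal H^1(\Gamma_z)\,dz\gtrsim r^2$. Also $\mathcal H^1(\Gamma_z)\lesssim r$, and $\Gamma_z$ is empty outside a set of measure $O(r)$. Hence $\mathcal H^1(\Gamma_z)\gtrsim r$ on a set of measure $\gtrsim r$.

Apply Lemma \ref{lem:good} to $\Sigma$ with $m=2$, and split $\Gamma_z$ according to the piece that contains a nearest point of $\Sigma$. Split it further by Lemma \ref{lem:good} with $m=1$, and then into connected components. Replace $\Gamma_z$ by the longest of the $O(1)$ resulting sets. Its diameter is $\gtrsim r$. Since $2C_0\kappa<1$, pigeonholing gives a set $G$ with $|G|\gtrsim r$, a piece $\Sigma'$ and an interval $J\in\D_\kappa$ with the following properties. The piece $\Sigma'$ has order $2$ on $J$. For $z\in G$, the arc $\Gamma_z$ has order $1$ on $J$ and lies within $C\tau r$ of $\Sigma'$.

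Subtract $\phi_0$ from all curves and divide by $r$. For $\phi,\psi\in\bigcup_{z\in G}\Gamma_z$ we then have
\begin{equation}\label{eq:approx}
|\phi-\psi|\lesssim|\phi(t)-\psi(t)|+|\phi'(t)-\psi'(t)|+\tau,\qquad t\in J.
\end{equation}
Evaluation at any $t\in J$ maps $\Gamma_z$ onto an interval in a bi-Lipschitz way. The induced ordering of $\Gamma_z$ does not depend on $t$, because distinct members never meet over $J$. So we may choose a middle point $\phi_z\in\Gamma_z$ such that, for every $t\in J$, each number within $c$ of $\phi_z(t)$ is the value at $t$ of a member of $\Gamma_z$.

\medskip\noindent{\it Step 3: compression.}
Let $t_0<\dots<t_n$ divide $J$ into intervals of length $h=|J|/n$. Let $\epsilon_0$ be a small constant, and take $\tau=2^{-n}\epsilon_0$. We slide the curves $\phi_z$ along the arcs $\Gamma_z$ in stages $i=0,\dots,n$. After stage $i$, the set $G$ will be divided into $O(2^i\epsilon_0^{-2})$ groups. Within a group, the curves will have the same value at $t_i$, and their slopes at $t_i$ will lie in an interval of length $\epsilon_i:=2^{-i}(1+Ch)^i\epsilon_0$. Note that $\tau\le\epsilon_i\simeq2^{-i}\epsilon_0$.

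At stage $0$, move each curve by $O(\epsilon_0)$ so that its value at $t_0$ is a multiple of $\epsilon_0$, and group the curves by value and slope.

Suppose stage $i$ is complete. By \eqref{eq:approx}, each group has diameter $O(\epsilon_i)$. Its curves therefore stay within $O(h\epsilon_i)$ of each other on $[t_i,t_{i+1}]$. Split each group in two by halving its interval of slopes. Slide each curve by $O(h\epsilon_i)$, so that all curves of a new group agree at $t_{i+1}$. Their slopes at $t_{i+1}$ then differ by at most $\epsilon_i/2+O(h\epsilon_i)\le\epsilon_{i+1}$. This completes stage $i+1$. Each curve moves by $O(\epsilon_0)$ in total, so all moves are possible if $\epsilon_0$ is small.

After stage $i$, a curve moves by only $O(h\epsilon_i)$ more. So over $[t_i,t_{i+1}]$, the final curves of a stage $i$ group lie in a strip of height $O(h\epsilon_i)$. All these strips together have area
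\[
\lesssim\sum_{i<n}2^i\epsilon_0^{-2}h^2\epsilon_i\lesssim1/n.
\]
Undoing the normalizations, we obtain an open set $E_n$ within $O(r)$ of $\phi_0$. It satisfies $|E_n|\lesssim r/n$, and $\M_\gamma\one_{E_n}\ge\kappa|I|$ on $G_n:=G$.
\end{proof}

\section{Local smoothing and orthogonality}

The estimate in the next lemma is of the kind proved in \cite{CGY23,CCGSYZ} for cinematic families. It is obtained from decoupling by the iteration of Pramanik and Seeger \cite{PS07}. We need it uniformly over regular families, so we give a proof.

We use the theorem of Bourgain, Demeter and Guth \cite{BDG16} in the following form. Let $q=D(D+1)$, and divide $[0,1]$ into intervals $J_i$ of length $h$. If $G_i$ has Fourier support within $O(h^D)$ of $\{(t,\dots,t^D):t\in J_i\}$, then
\begin{equation}\label{eq:bdg}
\Big\|\sum_iG_i\Big\|_{L^q(\R^D)}^q\lesssim_{D,\epsilon}h^{1-q/2-\epsilon}\sum_i\|G_i\|_{L^q(\R^D)}^q.
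\end{equation}

\begin{lemma}\label{lem:ls}
Let $\F$ be a regular family on an interval $J$, and let $\epsilon>0$. There is $q<\infty$ such that, for $L\ge1$ and every $\delta$-separated $\B\subset\F$ of diameter at most $L\delta$,
\[
\sum_{\phi\in\B}\Big|\int_JQ_\delta f(t,\phi(t))\,dt\Big|^q\lesssim_\epsilon L^\epsilon\delta^{-1}\|f\|_q^q.
\]
The exponent $q$ depends only on $N$ and $\epsilon$. The constant depends also on $|J|$ and the constants in \eqref{eq:regular}.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ls}]
Subtract a member of $\B$ from all curves and dilate the second variable. We may then assume that $\delta=1$ and that $\|\phi\|_{C^n}\lesssim_nL$ on $\B$.

We first treat polynomials. Let $q=D(D+1)$, and let $h$ be the reciprocal of a large integer. For $g$ with frequencies in $[1,1+h^D]$ in the second variable, put
\[
G(a)=\int_0^1g(t,a_0+a_1t+\dots+a_Dt^D)\,dt.
\]
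Let $A(L)$ be the best constant in $\int_{\R\times B}|G|^q\le A(L)\|g\|_q^q$, over all such $g$ and all balls $B\subset\R^D$ of radius $L$. By H\"older's inequality, $A(L)\lesssim L^D$.

Write $G=\sum G_i$, where $G_i$ is the integral over $J_i=[t_i,t_i+h]$. For fixed $a_0$, the functions $G_i$ have the Fourier supports required in \eqref{eq:bdg}. If $L\ge h^{-D}$, this remains true after multiplication by a Schwartz cutoff adapted to $B$ with frequencies $O(1/L)$. The substitution $t=t_i+hs$ changes the coefficients $a$ by a linear map of determinant $h^{q/2}$. This map sends $\R\times B$ into $\R\times B'$, where $B'$ has radius $C_DhL$. Hence
\[
\int_{\R\times B}|G_i|^q\le h^{q-q/2-1}A(C_DhL)\|g\|^q_{L^q(J_i\times\R)}.
\]
The same bound holds for all translates of $B$, which takes care of the tails of the cutoff. So \eqref{eq:bdg} gives $A(L)\le C_{D,\epsilon}h^{-\epsilon}A(C_DhL)$ for $L\ge h^{-D}$. Fix $h$ small and iterate. We get $A(L)\lesssim L^{4\epsilon}$.

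Split the support of $\widehat\vartheta$ into $O_h(1)$ short intervals and dilate each of them. This extends the bound to $g=Q_1f$. In that case $G$ has bounded Fourier support in $\R^{D+1}$, so its values are controlled by its local averages. Renaming $\epsilon$, we obtain
\begin{equation}\label{eq:polyls}
\sum_{a}|G(a)|^q\lesssim_{D,\epsilon}ML^{\epsilon}\|f\|_q^q
\end{equation}
for every collection of points $a=O(L)$ with at most $M$ points in each unit ball.

We return to $\B$. Divide $J$ into intervals $[t_i,t_i+h]$, now with $h\simeq L^{-\epsilon}$. Put $f_i(s,y)=f(t_i+hs,y)$ for $0\le s\le1$. Choose $D\ge N$ so large that $\phi(t_i+hs)$ differs from its Taylor polynomial of degree $D$ by $O(L^{-N-1})$. By Bernstein's inequality, replacing the curve by this polynomial changes the integral of $Q_1f_i$ by $O(L^{-N-1}\|f_i\|_q)$. This is harmless because $\#\B\lesssim L^{N+1}$.

By \eqref{eq:regular}, the polynomials of $\phi$ and $\psi$ are at distance $\gtrsim h^N|\phi-\psi|$. So \eqref{eq:polyls} applies with $M\lesssim h^{-N(N+1)}$. By H\"older's inequality in $i$, the sum in the lemma is
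\[
\lesssim h^{-N(N+1)}L^\epsilon\sum_ih\|f_i\|_q^q\lesssim L^{(N^2+N+1)\epsilon}\|f\|_q^q.
\]
Renaming $\epsilon$ finishes the proof.
\end{proof}

Let $J\subset[0,1]$, and let $\chi$ be a smooth function supported in $3J$ with $0\le\chi\le1$. For $\phi\in\F_I$ put
\[
e_\phi(t,y):=\chi(t)\,\delta^{-1}\vartheta\big((y-\phi(t))/\delta\big).
\]
If $F=P_\delta f$, then $\langle F,e_\phi\rangle=\int F(t,\phi(t))\chi(t)\,dt$. By Schur's test,
\begin{equation}\label{eq:schur}
\sum_{\phi\in\B}|\langle F,e_\phi\rangle|^2\le\|F\|_2^2\,\max_{\phi\in\B}\sum_{\psi\in\B}|\langle e_\phi,e_\psi\rangle|.
\end{equation}

\begin{lemma}\label{lem:orth}
Let $\B\subset\F_I$ be $\delta$-separated. The following hold, with constants depending on $\chi$.
\begin{enumerate}
\item[(1)] Let $|\phi-\psi|=L\delta\ge\delta$. If $\{\phi,\psi\}$ has order $2$ on $J$, then $|\langle e_\phi,e_\psi\rangle|\lesssim\delta^{-1}L^{-N-2}$. If it has order $3$ on $J$, then $|\langle e_\phi,e_\psi\rangle|\lesssim\delta^{-1}L^{-1/2}$.
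\item[(2)] Suppose that $|\phi-\psi|\lesssim\delta+|(\phi-\psi)(t)|+|(\phi-\psi)'(t)|$ for all $\phi,\psi\in\B$ and $t\in\operatorname{supp}\chi$. Then $\sum_{\phi\in\B}|\langle F,e_\phi\rangle|^2\lesssim\delta^{-1}\|F\|_2^2$.
\item[(3)] Suppose that $|F|\lesssim1$ and that $|\langle F,e_\phi\rangle|\ge\lambda$ on $\B$, where $0<\lambda\le1$. Then every ball of radius $L\delta\ge\delta$ contains $O(\lambda^{-C}L^{5/4})$ members of $\B$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:orth}]
(1) Put $\Delta=(\phi-\psi)/|\phi-\psi|$, which is bounded in every $C^n$. By Plancherel's theorem,
\[
\langle e_\phi,e_\psi\rangle=c\,\delta^{-1}\iint e^{iL\eta\Delta(t)}\chi(t)^2\,\widehat\vartheta(\eta)^2\,dt\,d\eta.
\]
Where $|\Delta|+|\Delta'|\gtrsim1$, integrate by parts in $(t,\eta)$. Where $|\Delta''|\gtrsim1$, use van der Corput's lemma in $t$.

(2) Pairs at distance at least $C\delta$ satisfy the order $2$ inequality on the support of $\chi$. A ball of radius $L\delta$ contains $O(L^{N+1})$ members of $\B$. Now use (1) and \eqref{eq:schur}.

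(3) Let $\phi_0\in\B$ lie in the ball. Restrict $F$ to the strip $|y-\phi_0(t)|\le CL\delta/\lambda$. For $\phi$ in the ball, this changes $\langle F,e_\phi\rangle$ by at most $\lambda/2$. Apply Lemma \ref{lem:ls}, with $\epsilon=1/4$, to $\chi$ times the restricted function. The number of curves is $\lesssim\lambda^{-q-1}L^{5/4}$.
\end{proof}

\section{Sharp $L^p$ bounds: One parameter}

In this section and the next, fix $\kappa$, an interval $I$ with $|I|\le\ell_0(\kappa)$, and a Borel function $v:Z\to V$. Put $\phi_z:=\gamma_{z,v(z)}\in\F_I$. Constants may depend on $\kappa$, but not on $I$ or $v(\cdot)$. For each $z$ we will declare a few intervals of $\D_\kappa$ exceptional. We write $Z_J$ for the Borel set of points $z$ for which $J$ is not exceptional.

\begin{proposition}\label{prop:one}
Let $d=1$, and assume that $\gamma$ is not strongly degenerate. Suppose that $W\ge1$ and that $|S(B(\phi,r))|\le Wr$ for all $\phi\in\F_I$ and $r>0$. One can choose at most $4C_0$ exceptional intervals for each $z$ so that
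\[
\int_{Z_J}\Big(\int_J|f(t,\phi_z(t))|\,dt\Big)^pdz\lesssim_{p,\epsilon}W|I|^{-\epsilon}\|f\|_p^p
\]
for all $J\in\D_\kappa$, $p>2$ and $\epsilon>0$.
\end{proposition}

The proof occupies the rest of the section.

\subsection{Three scales attached to a point}

By the monotonicity theorem, there are $O(1)$ definable functions $v_i(z)$ that cut $V$ into closed intervals on which the continuous function $v\mapsto\sigma(\gamma_{z,v})$ is monotone. The set $X'$ of all pairs $(z,\gamma_{z,v_i(z)})$ has dimension $2$. Let $\F'$ be its projection to $\F_I$. Let $\Lambda$ be the set given by Lemma \ref{lem:skel} for $X'$ and $m=2$, so that $\dim\Lambda\le1$.

Take an interval of monotonicity that contains $v(z)$. Let $\alpha_z\in\F'$ be the curve at the end of this interval where $\sigma$ is smallest. Let $\beta_z\in\Lambda$ be a point nearest to $\alpha_z$, and let $\widetilde\phi_z\in\Sigma$ be a point nearest to $\phi_z$. We make these choices definably in $(z,v)$. Put
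\[
\sigma_z=|\phi_z-\widetilde\phi_z|,\qquad s_z=|\phi_z-\alpha_z|,\qquad\rho_z=|\alpha_z-\beta_z|,\qquad R_z=\max\{s_z,\rho_z\}.
\]

Apply Lemma \ref{lem:good} to $\F_I,\Sigma,\F',\Lambda$ with $m=3,2,2,1$, respectively. The exceptional intervals of $z$ are those discarded for the four pieces that contain $\phi_z,\widetilde\phi_z,\alpha_z,\beta_z$.

Fix $J$. It suffices to treat a set $Z'\subset Z_J$ on which the four pieces are fixed. We may also replace $\one_J$ by a bump function $\chi$ supported in an interval around a point $t_0\in J$, whose length is a sufficiently small constant. Write
\[
Af(z):=\int f(t,\phi_z(t))\chi(t)\,dt.
\]
We will prove that, for $f\in C_c(\R^2)$ with $0\le f\le1$ and for $0<\lambda\le1$,
\begin{equation}\label{eq:rwt}
|\{z\in Z':Af(z)>\lambda\}|\lesssim_\epsilon W|I|^{-\epsilon}\lambda^{-2-\epsilon}\|f\|_2^2.
\end{equation}
By monotone convergence and outer regularity, \eqref{eq:rwt} extends to indicators of Borel sets. Interpolation with the trivial $L^\infty$ bound then gives Proposition \ref{prop:one}.

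We use the decomposition
\begin{equation}\label{eq:dec}
Af(z)=A\Pi_{R_z}f(z)+\sum_{\delta<R_z}AP_\delta f(z).
\end{equation}

\subsection{Low frequencies}

Fix $t\in\operatorname{supp}\chi$, $y\in\R$ and $r>0$. Consider the points $z\in Z'$ with $|\phi_z(t)-y|\le r$ and $R_z\le r$. They satisfy $|\phi_z-\beta_z|\le2r$, and the curves $\beta_z$ belong to a set of order $1$. So all these $\phi_z$ lie in one ball of radius $O(r)$, and the points $z$ form a set of measure $O(Wr)$.

Thus $z\mapsto(\phi_z(t),R_z)$ pushes Lebesgue measure on $Z'$ forward to a Carleson measure on the closed upper half-plane, with constant $O(W)$. Carleson's embedding theorem gives
\[
\int_{Z'}|\Pi_{R_z}f(t,\phi_z(t))|^2\,dz\lesssim W\|f(t,\cdot)\|_2^2.
\]
Integrating in $t$, we see that the first term of \eqref{eq:dec} satisfies \eqref{eq:rwt}.

\subsection{High frequencies}

Suppose that $\phi_z\in B(\phi,\delta)$, $s_z>\delta$ and $\sigma_z\le\delta/K$. Follow the path $v\mapsto\gamma_{z,v}$ from $\phi_z$ towards $\alpha_z$, for a length $\delta$. It stays in $B(\phi,2\delta)$, and $\sigma$ does not increase along it. Lemma \ref{lem:thin} therefore gives
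\begin{equation}\label{eq:near}
|\{z:\ \phi_z\in B(\phi,\delta),\ s_z>\delta,\ \sigma_z\le\delta/K\}|\lesssim|I|^{-3N}K^{-c}\delta.
\end{equation}
Letting $K\to\infty$ shows that $\{z:\sigma_z=0<s_z\}$ is a null set. We discard it.

For every remaining $z$, each dyadic $\delta<R_z$ satisfies one of the following for some dyadic $K\ge1$:
\begin{enumerate}
\item[(i)] $s_z\le\delta$ and $K\delta<\rho_z\le2K\delta$;
\item[(ii)] $s_z>\delta$ and $\delta/(2K)<\sigma_z\le\delta/K$;
\item[(iii)] $s_z>\delta$ and $K\delta<\sigma_z\le2K\delta$.
\end{enumerate}
Fix one of the three cases, and let $Z_{\delta,K}$ be the set of $z\in Z'$ that satisfy it.

\begin{claim}\label{claim:main}
Let $F=P_\delta f$ and $0<\lambda\le1$. Then
\[
|\{z\in Z_{\delta,K}:|AF(z)|>\lambda\}|\lesssim W\min\big\{\lambda^{-2},\ (\lambda|I|)^{-C}K^{-c}\big\}\|F\|_2^2.
\]
\end{claim}

Let us first deduce \eqref{eq:rwt}. Given $z$, $K$ and the case, there is at most one corresponding $\delta$. So if the sum in \eqref{eq:dec} exceeds $\lambda/2$, then $z\in Z_{\delta,K}$ and $|AP_\delta f(z)|\gtrsim\lambda/\log^2(2K)$ for some case and some $\delta,K$. By a weighted geometric mean, the minimum in the claim is at most $\lambda^{-2-\epsilon}|I|^{-\epsilon}K^{-c(\epsilon)}$, with $c(\epsilon)>0$. We can therefore sum over $K$. The sum over $\delta$ is controlled by $\sum_\delta\|P_\delta f\|_2^2\lesssim\|f\|_2^2$. This gives \eqref{eq:rwt}.

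\begin{proof}[Proof of Claim \ref{claim:main}]
Let $\B$ be a maximal $\delta$-separated subset of
\[
\{\phi_z:\ z\in Z_{\delta,K},\ |AF(z)|>\lambda\}.
\]
The measure in the claim is at most $m_\delta\#\B$, where
\[
m_\delta:=\sup_{\phi\in\B}|\{z\in Z_{\delta,K}:\phi_z\in B(\phi,\delta)\}|.
\]

In cases (i) and (ii), $\B$ lies within $\delta$ of a set of order $2$, namely a piece of $\F'$ or of $\Sigma$. By Lemma \ref{lem:orth}(2), $\#\B\lesssim\lambda^{-2}\delta^{-1}\|F\|_2^2$. In case (i), the curves $\alpha_z$ of the points counted in $m_\delta$ lie in a ball of radius $4\delta$, whose center is at distance at least $K\delta$ from $\Lambda$. Lemma \ref{lem:skel} for $X'$ gives $m_\delta\lesssim W\delta/K$. In case (ii), \eqref{eq:near} gives $m_\delta\lesssim\delta\min\{W,|I|^{-3N}K^{-c}\}$. This proves the claim in these two cases.

In case (iii), Lemma \ref{lem:skel} gives $m_\delta\lesssim W\delta/K$. It remains to show that
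\begin{equation}\label{eq:count}
\#\B\lesssim\min\{\lambda^{-2}K,\ \lambda^{-C}K^{3/4}\}\,\delta^{-1}\|F\|_2^2.
\end{equation}

For the first bound, take $H$ from Lemma \ref{lem:height} with $k=1$. On $\B$ we have $|H|\lesssim K\delta$. Split $\B$ into $O(K)$ classes on each of which $H$ varies by at most $\delta$. By \eqref{eq:height}, each class satisfies the inequality in Lemma \ref{lem:orth}(2) at $t=t_0$. It then satisfies it on all of $\operatorname{supp}\chi$, because this support is short. So each class has $O(\lambda^{-2}\delta^{-1}\|F\|_2^2)$ members.

For the second bound, note that every pair in $\B$ has order $3$. Pairs at distance at least $CK\delta$ have order $2$, because $\B$ lies within $2K\delta$ of a set of order $2$. By parts (1) and (3) of Lemma \ref{lem:orth}, summing over dyadic $L$,
\[
\sum_{\psi\in\B}|\langle e_\phi,e_\psi\rangle|\lesssim\frac{\lambda^{-C}}\delta\Big(\sum_{L\le CK}L^{\frac54-\frac12}+\sum_{L>CK}L^{\frac54-N-2}\Big)\lesssim\frac{\lambda^{-C}K^{3/4}}\delta.
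\]
Inserting this in \eqref{eq:schur} completes the proof of \eqref{eq:count}.
\end{proof}

\section{Sharp $L^p$ bounds: Several parameters}

Let $\phi^\delta$ denote the vertical $\delta$-neighborhood of the graph of $\phi$.

\begin{theorem}[Zahl, {\cite[Theorem 1.11]{Zah23}}]\label{thm:zahl}
Let $k\ge1$, let $J$ be a compact interval, and let $\G\subset C^\infty(J)$ be bounded in every $C^n$. Assume that
\[
\sum_{i\le k}|(\phi-\psi)^{(i)}(t)|\gtrsim\|\phi-\psi\|_{C^k(J)}\qquad\text{for all }\phi,\psi\in\G\text{ and }t\in J.
\]
If $\B\subset\G$ has at most $r/\delta$ members in each $C^k$ ball of radius $r\ge\delta$, then
\[
\Big\|\sum_{\phi\in\B}\one_{\phi^\delta}\Big\|_{\frac{k+1}k}\lesssim_\epsilon\delta^{-\epsilon}(\delta\#\B)^{\frac k{k+1}}.
\]
\end{theorem}

The constant is uniform over all families that satisfy the hypotheses with given constants. Otherwise there would be sets $\B_n$ and scales $\delta_n$ for which the estimate fails with constant $2^{n^2}$. For small $c$, the union of the sets $\{2^{-n}(1+c\phi):\phi\in\B_n\}$ is a single admissible family. The theorem for this family, at scale $c2^{-n}\delta_n$, gives a contradiction.

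The next lemma trades one dimension of a measure for one order of tangency. Its proof is a variant of Marstrand's slicing argument.

\begin{lemma}\label{lem:slice}
Let $k\ge1$, $0<\delta<1/2$ and $\delta\le\sigma\lesssim1$. Let $\G$ be a regular family on an interval around $t_0$, and let $H:\G\to\R$ satisfy $|H|\le C_1\sigma$ and \eqref{eq:height}. Let $\mu$ be a measure on $\G$ with
\[
\mu(B(\phi,r))\le Wr\min\{1,r/\sigma\}\qquad\text{for }r\ge\delta.
\]
Let $J'$ be an interval around $t_0$ whose length is a sufficiently small constant. Then, for $p>k+1$ and $\epsilon>0$,
\[
\int\Big(\int_{J'}f^\delta(t,\phi(t))\,dt\Big)^pd\mu(\phi)\lesssim_{p,\epsilon}\delta^{-\epsilon}W\|f\|_p^p.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:slice}]
Take all graphs over $J'$, and write $\|\mu\|$ for the total mass. Let $E$ be a Borel set, and restrict $\mu$ to the curves with $|E\cap\phi^\delta|\ge\lambda\delta$. By interpolation with $L^\infty$, it suffices to show that
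\begin{equation}\label{eq:slicegoal}
\|\mu\|\lesssim\delta^{-\epsilon}W\lambda^{-k-1}|E|.
\end{equation}

Tile $\R^{k+1}$ by cubes of side $\sigma$. Losing a factor $2^{k+1}$, we may assume that the points $\jet_k\phi$ lie in cubes that are $\sigma$-separated. On each such cube $Q$, with corner $x_Q$, define
\[
\Theta(x)=(C_1+k+2)\sigma\xi_Q+\xi_Q'\cdot(x-x_Q).
\]
Here the vectors $(\xi_Q,\xi'_Q)$ are independent and uniformly distributed in $[-1,1]^{k+2}$. The function $\Theta$ is always $O(1)$-Lipschitz on the union of the cubes. Define the random slice
\[
\mathcal S=\{\phi:\ |H(\phi)-\Theta(\jet_k\phi)|\le\delta\}.
\]
Each $\phi$ belongs to $\mathcal S$ with the same probability $\varpi=\delta/((C_1+k+2)\sigma)$.

For curves over different cubes, these events are independent. If $\phi,\psi\in\mathcal S$ lie over the same cube $Q$, then
\[
|H(\phi)-H(\psi)-\xi_Q'\cdot(\jet_k\phi-\jet_k\psi)|\le2\delta.
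\]
When $|\phi-\psi|\ge C\delta$, this and \eqref{eq:height} force $|\jet_k\phi-\jet_k\psi|\simeq|\phi-\psi|$. The displayed event then has probability $O(\delta/|\phi-\psi|)$, and it depends only on $\xi_Q'$. In all cases,
\[
\mathbb P(\phi,\psi\in\mathcal S)\lesssim\varpi^2\Big(1+\frac\sigma{\delta+|\phi-\psi|}\Big).
\]

Let $\mu_{\mathcal S}=\varpi^{-1}\mu|_{\mathcal S}$, so that $\mathbb E\|\mu_{\mathcal S}\|=\|\mu\|$. For $r\ge\delta$, summing over dyadic distances $r'$ gives
\[
\mathbb E\int\mu_{\mathcal S}(B(\phi,r))\,d\mu_{\mathcal S}(\phi)\lesssim\|\mu\|\sum_{\delta\le r'\le2r}\Big(1+\frac\sigma{r'}\Big)Wr'\min\Big\{1,\frac{r'}\sigma\Big\}\lesssim Wr\|\mu\|.
\]
Let $W'=CW\log(1/\delta)$. Remove the curves $\phi$ for which $\mu_{\mathcal S}(B(\phi,r))>W'r$ for some dyadic $r$ with $\delta\le r\lesssim1$. By Markov's inequality, the expected mass removed is at most $\|\mu\|/2$. So some slice has a subset $\mathcal S'$ that carries a measure $\mu'$ with
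\[
\|\mu'\|\ge\|\mu\|/2,\qquad\mu'(B(\phi,r))\lesssim W'r\quad\text{for }r\ge\delta.
\]

On $\mathcal S$ we have $|\phi-\psi|\lesssim|\jet_k\phi-\jet_k\psi|+\delta$. As $J'$ is short, every $C\delta$-separated subset of $\mathcal S$ satisfies the tangency hypothesis of Theorem \ref{thm:zahl} on $J'$. On such a subset, $|\phi-\psi|\simeq\|\phi-\psi\|_{C^k(J')}$.

Let $\B\subset\mathcal S'$ be maximal among the $C\delta$-separated sets that satisfy the ball condition of that theorem. By maximality, each $\phi\in\mathcal S'$ is the center of a ball, of some radius $r\ge\delta$, that contains $\gtrsim r/\delta$ members of $\B$. Vitali's covering lemma gives $\|\mu'\|\lesssim W'\delta\#\B$. Finally, H\"older's inequality and Theorem \ref{thm:zahl} give
\[
\lambda\delta\#\B\le\int_E\sum_{\phi\in\B}\one_{\phi^\delta}\lesssim\delta^{-\epsilon}|E|^{\frac1{k+1}}(\delta\#\B)^{\frac k{k+1}}.
\]
These two bounds imply \eqref{eq:slicegoal}.
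\end{proof}

\begin{proposition}\label{prop:many}
Let $d\ge1$. Suppose that $|S(B(\phi,r))|\le Wr$ for all $\phi\in\F_I$ and $r\ge\delta$. One can choose at most $2C_0$ exceptional intervals for each $z$ so that
\[
\int_{Z_J}\Big(\int_Jf^\delta(t,\phi_z(t))\,dt\Big)^pdz\lesssim_{p,\epsilon}\delta^{-\epsilon}W\|f\|_p^p
\]
for all $J\in\D_\kappa$, $p>d_\gamma+1$ and $\epsilon>0$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:many}]
Let $k=d_\gamma$. Apply Lemma \ref{lem:good} to $\F_I$ with $m=k+2$, and to $\Sigma$ with $m=k+1$. The exceptional intervals of $z$ are those discarded for the piece containing $\phi_z$ and for the piece containing a nearest point of $\Sigma$. Fix $J$ and the two pieces.

At the cost of a factor $O(\log(1/\delta))$, restrict to the points $z$ with $\max\{\sigma(\phi_z),\delta\}\in[\sigma,2\sigma)$, where $\sigma=2^j\delta$ for some $j\ge0$. Let $\mu$ be the image of Lebesgue measure on this set under $z\mapsto\phi_z$. By Lemma \ref{lem:skel}, $\mu(B(\phi,r))\lesssim Wr\min\{1,r/\sigma\}$ for $r\ge\delta$. For each $t_0\in J$, Lemma \ref{lem:height} provides $H$ with $|H(\phi_z)|\lesssim\sigma$. Cover $J$ by $O(1)$ intervals $J'$, and apply Lemma \ref{lem:slice}.
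\end{proof}

\section{Sharp $L^p$ bounds: Finishing the proof}

We remove the exceptional intervals by induction on scales. What makes this possible is that their number does not depend on $\kappa$.

\begin{lemma}\label{lem:tree}
Let $1\le p_0<p<\infty$ and $A>0$, and let $f^*$ stand for either $|f|$ or $f^\delta$. Suppose that for every $\kappa$, every $I$ with $|I|\le\ell_0(\kappa)$ and every $v(\cdot)$, one can choose at most $4C_0$ exceptional intervals for each $z$ so that
\[
\int_{Z_J}\Big(\int_Jf^*(t,\phi_z(t))\,dt\Big)^pdz\lesssim_\kappa A|I|^{1-p_0}\|f\|_p^p\qquad\text{for all }J\in\D_\kappa.
\]
Then $\|\M_\gamma f^*\|_p^p\lesssim A\|f\|_p^p$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:tree}]
Choose $\kappa$ with $4C_0\kappa^{1-p_0/p}\le1/2$. Let $f\in C_c(\R^2)$, and linearize the supremum by a Borel function $v(z)$. Divide $I_0$ into $O(1)$ equal intervals of length at most $\ell_0(\kappa)$. These form generation $0$. Each interval $I$ has $1/\kappa$ children, which correspond to the members of $\D_\kappa$.

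Let $g_I(z)$ be the integral of $f^*(t,\gamma_{z,v(z)}(t))$ over the children of $I$ that are not exceptional for $z$. Rescaling the hypothesis gives
\[
\|g_I\|_p^p\lesssim A|I|^{p-p_0}\|f\|^p_{L^p(I\times\R)}.
\]
Call an interval active for $z$ if it has generation $0$, or if it is an exceptional child of an active interval. Generation $n$ has $O((4C_0)^n)$ active intervals, and their total length tends to $0$. Therefore
\[
\int_{I_0}f^*(t,\gamma_{z,v(z)}(t))\,dt=\sum_{I\text{ active}}g_I(z)\lesssim\sum_{n\ge0}(4C_0)^n\Big(\sum_{I\text{ of generation }n}g_I(z)^p\Big)^{1/p}.
\]
The $L^p$ norm of the right side is $\lesssim A^{1/p}\|f\|_p\sum_n(4C_0\kappa^{1-p_0/p})^n$, and the series converges.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:dich} and \ref{thm:sharp}]
The negative statements follow from Subsection \ref{sec:knapp} and Proposition \ref{prop:nik}. Suppose that $\gamma$ is not strongly degenerate. Then $2\le p_\gamma<\infty$, by Subsection \ref{sec:knapp} and \eqref{eq:finite}. Given $p>p_\gamma$, choose $p_\gamma<p_1<p_0<p$. Apply Proposition \ref{prop:one} with $W=C|I|^{1-p_1}$ and $\epsilon=p_0-p_1$. Then apply Lemma \ref{lem:tree}.
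\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eps}]
By Subsection \ref{sec:knapp}, condition \eqref{eq:knappeps} is necessary, and it implies $p\ge d_\gamma+1$. Assume that it holds. Then Proposition \ref{prop:many} applies with $W=C_\epsilon\delta^{-\epsilon}|I|^{1-p}$. By Lemma \ref{lem:tree}, $\M_\gamma^\delta$ has norm $O_\epsilon(\delta^{-\epsilon})$ on $L^{p_1}$ for every $p_1>p$. Interpolate with the trivial bound $O(\delta^{-1})$ on $L^1$, and take $p_1$ close to $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
Assume (b). Take $f(t,y)=\one_{I_0}(t)g((y-\gamma_u(t))/\delta)$, where $g$ is a Schwartz function with $P_1g(0)=1$. Then $\M_\gamma P_\delta f\gtrsim1$ on $S_{I_0}(u,c'\delta)$ for a small constant $c'$. So this shadow has measure $O(\delta^{1+cp})$, which gives (a).

Assume (a). By Lemma \ref{lem:power}, $|S_{I_0}(u,r)|\lesssim r^{1+c}$. Divide $I_0$ into $O(1)$ short intervals $I$, and cover $\F_I$ by boundedly overlapping $\delta$-balls. From each ball choose a curve along which the integral of $P_\delta f$ over $I$ is largest in absolute value. These curves split into $O(1)$ sets that are $\delta$-separated, and each ball has a shadow of measure $O(\delta^{1+c})$. Lemma \ref{lem:ls} with $\epsilon=c/2$ gives
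\begin{equation}\label{eq:hfd}
\|\M_\gamma P_\delta f\|_q^q\lesssim\delta^{c/2}\|f\|_q^q,
\end{equation}
which is (b).

Let $M_2$ be the Hardy--Littlewood maximal operator in the second variable. Then $\M_\gamma P_\delta f\lesssim\M_\gamma^\delta(M_2f)$ pointwise. By Theorem \ref{thm:eps}, $\M_\gamma P_\delta$ has norm $O(\delta^{-\epsilon})$ on $L^p$ for every $p>p_\gamma$. Interpolation with \eqref{eq:hfd} gives (b) for all $p\in(p_\gamma,\infty)$. We sum over $\delta$ and use the trivial bound $\M_\gamma\Pi_1f\lesssim\|f\|_p$. This shows that $\M_\gamma$ is bounded for $p>p_\gamma$. Sharpness was shown in Subsection \ref{sec:knapp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cine}]
Unboundedness for $p\le d+1$ was shown in Subsection \ref{sec:knapp}. For the positive part, compactness and positivity allow us to assume that $U$ and $I_0$ are small. By the inverse function theorem, $\{\gamma_u\}$ is then a regular family, with $N=d+1$ and distance $|u-u'|$.

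For any Borel function $v(z)$, the image $\mu$ of Lebesgue measure under $z\mapsto\gamma_{z,v(z)}$ satisfies $\mu(B(\phi,r))\lesssim r^2$. So Lemma \ref{lem:slice} applies with $k=d$, $\sigma=1$ and $H(\phi)=\phi^{(d+1)}(t_0)$. It shows that $\M^\delta_\gamma$ has norm $O(\delta^{-\epsilon})$ on $L^p$ for $p>d+1$. Shadows of $\delta$-balls have measure $O(\delta^2)$, so Lemma \ref{lem:ls} gives \eqref{eq:hfd}. (This decay is also proved in \cite{CCGSYZ}.) Neither lemma uses analyticity. We conclude by interpolation, as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
For $p\le D$, use the last example of Subsection \ref{sec:knapp}, choosing $t_0$ with $0<x_0-t_0<1$.

Let $D<p<\infty$ and $f\ge0$. By translation invariance and locality in $x$, we may take $x\in[0,1]$. We then enlarge the range of $t=x-\theta$ to $[-1,1]$. Let $\M_n$ be the resulting operator, with the supremum restricted to $2^n\le\max_j|v_j|\le2^{n+1}$. By Subsection \ref{sec:poly} and Theorem \ref{thm:decay}, $\M_0P_\delta$ has norm $O(\delta^c)$ from $L^p(\R^2)$ to $L^p([0,1]^2)$. The kernel of $P_\delta$ decays rapidly, so we may sum over vertical translates of the square. After dilating the second variable, we get
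\[
\|\M_nP_{2^n\delta}f\|_{L^p([0,1]\times\R)}\lesssim\delta^c\|Q_{2^n\delta}f\|_p,\qquad n\in\mathbb Z,\ \delta<1.
\]
Since $\sum_n\|Q_{2^n\delta}f\|_p^p\lesssim\|f\|_p^p$, we can take the $\ell^p$ norm in $n$ and then sum over dyadic $\delta<1$. The remaining terms satisfy
\[
\M_n\Pi_{2^n}f(x,y)\lesssim\int_{-1}^1M_2f(t,y)\,dt
\]
uniformly in $n$. This finishes the proof.
\end{proof}

\end{document}
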